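# Tightness of closed contact 3-manifolds is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that decides whether a closed contact 3-manifold, presented by an open book or a contact surgery diagram, is tight. The method also classifies the tight contact structures on most Dehn fillings of any one-cusped hyperbolic manifold.

## 1. Introduction

The Heegaard Floer contact invariant can certify tightness, but it vanishes on many tight structures, including those with Giroux torsion [GHV] and those given by isolating dividing sets [Mas]. Mathews [Ma2] derived both vanishing theorems from the combinatorics of chord diagrams and bypasses. We show that this combinatorics, used directly rather than through a linear invariant, decides tightness in general.

**Theorem A.** *There is an algorithm which, given an open book of a closed 3-manifold, decides whether the supported contact structure is tight.*

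Contact surgery diagrams can be converted into open books [Av], so they may also be used as input.

**Theorem B.** *Let $X$ be a compact oriented 3-manifold with one-cusped hyperbolic interior. For every slope $\mu$ outside a finite union of lines in $H_1(\partial X;\mathbb R)$, one can compute from $(X,\mu)$ a list containing exactly one representative of each isotopy class of tight contact structures on the filling $X(\mu)$.*

**Previous results.** Honda [Ho2] gave an algorithm deciding tightness on handlebodies. Baldwin [Ba] gave one for open books with once-punctured torus pages. For general closed manifolds, tightness was characterized by Honda–Kazez–Matić [HKM] and by Wand [Wa], but both criteria quantify over infinitely many open books. The right-veering property of a single open book is decidable [OR], but does not imply tightness. Colin–Giroux–Honda [CGH] proved that a closed atoroidal manifold has finitely many tight structures, and asked for effective estimates. Overtwistedness can be confirmed by exhaustive search. To my knowledge, no general procedure for confirming tightness was known.

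**Outline.** Using Wand's surgery theorem, we reduce to Dehn fillings that have almost no normal tori (§3). In such a filling we choose a Legendrian graph with handlebody exterior. The manifold is overtwisted exactly when some stabilization of the graph has overtwisted exterior. Honda's algorithm tests each stabilization, so the problem is to bound the search.

A graph with very negative twisting has either ample room to destabilize or a long periodic region (§6). This step adapts the normal surface idea of [CGH]. We then prove that all simplifications of such a graph are connected through simpler graphs. Every path to an overtwisted exterior can therefore be pushed into a computable finite set (§§7–9). We make no claim about running time.

## 2. Standard facts

Contact structures are positive and co-oriented. We use convex surface theory [Gi1, Ho1] and the following results.

**(F1)** A ball with convex boundary and connected dividing set $\gamma$ has a unique tight structure [El]. Call a bypass attaching arc *good* if surgery along it from inside leaves $\gamma$ connected. A good arc has a bypass inside the ball, and attaching a bypass along it from outside gives an overtwisted ball. Any other attaching arc has no bypass inside, and attaching one from outside gives a tight ball [Ho2].

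**(F2)** Convex surfaces that are isotopic relative to their Legendrian boundary are connected by a finite sequence of bypass attachments [Ho2].

**(F3)** Unknotted Legendrian arcs with fixed ends in a tight ball are determined by their twisting and rotation numbers, and are all stabilizations of one arc. This is [EF] for long knots. Smoothly isotopic Legendrian knots, or systems of arcs with fixed ends, become Legendrian isotopic after stabilization [FT, DG2]. The proof is local, so the Legendrian isotopy can be taken homotopic to the smooth one. In particular, in an overtwisted manifold some stabilization has overtwisted exterior.

**(F4)** On $T^2\times[0,1]$ with fixed convex boundary, the tight structures without Giroux torsion form finitely many classes up to isotopy and Dehn twists along a boundary-parallel torus. This is the relative finiteness theorem of [CGH].

**(F5)** A connected sum is tight if and only if both summands are [Co]. Legendrian surgery on a closed tight manifold is tight [Wa].

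**(F6)** Two open books support contactomorphic manifolds if and only if they have a common positive stabilization [Gi3, BHH, LV]. Hence each of the following can be confirmed by exhaustive search when it is true:

- two closed contact manifolds are contactomorphic;
- one is a Legendrian surgery on the other, so that suitable monodromies differ by positive Dehn twists along homologically nontrivial curves;
- a closed contact manifold is overtwisted, so that some supporting open book is a negative stabilization [HKM].

## 3. Reduction to special Dehn fillings

Let $X$ be a compact oriented 3-manifold with boundary a torus $T$, decomposed into truncated ideal polyhedra called *cells*. The words *edge* and *face* refer to interior edges and faces. The cells cut $T$ into *polygons*, whose vertices we call *feet*. The sides of a face are alternately *edge sides* and *boundary sides*.

Suppose $T$ has coordinates $(u,h)\in(\mathbb R/\mathbb Z)^2$ in which the polygons are strictly convex with rational vertices. Let $\mu$ be the slope of the horizontal circles $h=\text{const}$. Assume:

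**(M1)** The feet have distinct heights $h$, and horizontal segments in polygons have length less than $1$.

Each polygon then has a top and a bottom vertex. A disc in a cell is *normal* if its boundary meets the 1-skeleton, crosses each edge of the cell at most once, and meets each polygon in at most one arc, which separates top from bottom. Normal surfaces are built from normal discs. The discs parallel to the polygons form the *cusp torus*.

We call these data a *model* for $X(\mu)$ if also:

**(M2)** If the boundary of a normal surface $F$ consists of $\ell\ge0$ parallel copies of a generic horizontal circle, then $\chi(F)+\ell<0$, unless $F$ is a union of copies of the cusp torus.

The boundary of a normal surface is determined by its intersection numbers with the polygon sides. So (M2) can be checked by finitely many linear programs, and models can be enumerated.

**Lemma 3.1.** *If $X$ is hyperbolic, then $X(\mu)$ has a model for every $\mu$ outside a finite union of lines.*

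*Proof.* Take the Epstein–Penner decomposition into convex ideal polyhedra [EP]. If $\mu$ is longer than the diameter of every polygon, affine coordinates and a small perturbation of the feet give (M1). Only finitely many notions of normal disc occur as $\mu$ varies, so we fix one.

*Closed surfaces.* Give each disc of a closed normal surface the area $\sum(\text{exterior dihedral angles})-2\pi$. By Rivin's inequality this is nonnegative, and vanishes only for discs parallel to polygons [Ri, FG]. The areas sum to $-2\pi\chi$. This proves (M2) for $\ell=0$.

*Boundary curves.* A boundary curve of a normal surface is co-oriented by the upward direction on the sides it crosses. Every foot has a rising side and a falling side, so the curve cannot bound a disc in $T$. Hence every connected normal surface has $\chi\le0$. Since $X$ contains no properly embedded Möbius band, equality holds only for annuli and the cusp torus.

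*Annuli.* A normal annulus $A$ is parallel to an annulus $A'\subset T$. Let $Z$ be the other side of $A$. We use $A$ as a barrier, as in [JR]. Among tori in $\operatorname{int}Z$ parallel to $\partial Z$, choose one meeting the edges minimally. It is incompressible, so we may arrange that it meets each piece of $Z$ in a cell in discs that cross each edge segment of that piece at most once. A piece contains at most one segment of each edge of its cell, because $A$ is normal. The torus is therefore normal, and so is the cusp torus.

Thus $A$ lies in the collar cut off by the cusp torus. Each disc of $A$ projects onto a polygon, or onto the part of a polygon on one side of an arc of $\partial A$. Adjacent discs project to opposite sides of their common arc. The projection is therefore a nonnegative 2-chain homologous to $A'$ relative to its boundary, so it equals $A'$. The projected discs have disjoint interiors, and each contains a corner of a polygon. This bounds the length of $\partial A$. So the boundary slopes of normal annuli lie in a finite set $S$, which we take nonempty.

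*Conclusion.* Suppose $F$ violates (M2) with $\ell>0$. Write $F$ as a sum of fundamental normal surfaces, which come from a finite set independent of $\mu$. At most $\ell$ summands have $\chi<0$. The others sum to a union of annuli and tori, whose boundary class is a multiple of some $\sigma\in S$. Boundary classes are additive under the upward co-orientation. Hence $\ell|\mu\cdot\sigma|\le c\ell$, with $c$ independent of $\mu$. This confines $\mu$ to finitely many lines. ∎

Let $Y_j$ be contact $(+1/j)$-surgery on the right-handed Legendrian trefoil with $tb=1$. It is tight for every $j\ge1$ [LS].

**Proposition 3.2.** *For every closed connected contact manifold $M$ there are Legendrian surgeries*
$$M\#Y_j\longrightarrow M'\longrightarrow M\#Y',$$
*for some $j$ and some closed contact manifold $Y'$, such that $M'$ has a model. For any such surgeries, $M$ is tight if and only if $M'$ is tight.*

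*Proof.* The second statement follows from (F5).

Kawauchi [Ka] proved that any link in $M$ can be replaced by a link with hyperbolic exterior and the same proper sublinks. So there is a hyperbolic link $J\cup U$ in which $J$ is a right-handed trefoil in a ball and $U$ is an unknot. Make $J$ Legendrian with $tb=1$ in a Darboux ball. Make $U$ Legendrian, and stabilize it until it is Legendrian isotopic in $M$ into a Darboux ball.

Contact $(+1/j)$-surgery on $J$ gives $M\#Y_j$. For large $j$, the exterior $X$ of $U$ in this manifold is hyperbolic, by Thurston's Dehn surgery theorem. Choose a negative rational contact surgery on $U$ whose slope avoids the lines of Lemma 3.1, and call the result $M'$. Negative contact surgery is a sequence of Legendrian surgeries, and further Legendrian surgeries cancel the surgery on $J$ [DG1]. What remains is the connected sum of $M$ with a lens space. ∎

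## 4. Configurations and states

Fix a model with $m$ edges and write $M=X\cup V_0$, where $V_0$ is the filling solid torus. Let $V$ be the union of $V_0$ and neighborhoods of the edges, and let $W$ be its exterior. The faces cut the handlebody $W$ into balls, still called cells. The surface $\Sigma=\partial W$ consists of a punctured torus $T^\circ$ and annuli $A_1,\dots,A_m$. The faces cut these annuli into *strips*.

### Configurations

A *double helix* on a cylinder is a pair of parallel spirals. We measure height in half-turns, so that each spiral rises by $2$ per revolution. It is *left-handed* if it winds like the dividing set around a Legendrian arc with negative twisting.

Choose a dividing set $\Gamma_0$ on $\Sigma$ as follows. On $\partial V_0$ it is a left-handed double helix of two longitudes passing through all the feet. It is closer to horizontal than every polygon side, and makes at least ten turns between the heights of consecutive feet. On each $A_i$ it is a left-handed double helix of at least ten turns, transverse to the sides.

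Fix a horizontal annulus $A_0\subset T^\circ$ containing several turns. For $n=(n_0,\dots,n_m)\in\mathbb N^{m+1}$, obtain $\Gamma_n$ by adding $n_i$ turns in $A_i$. The handlebody $V$ has a unique tight structure with dividing set $\Gamma_n$.

A *configuration* $G$ is an isotopy class of contact structures on $W$ with dividing set some $\Gamma_n$. Its *level* is $|G|=\sum n_i$. We call $G$ tight or overtwisted according to its structure on $W$. Gluing in $V$ gives a contact structure $\xi_G$ on $M$. Every contact structure on $M$ arises this way, by realizing the core $K$ of $V_0$ and the edges as sufficiently stabilized Legendrians.

In each strip and polygon choose an *axis*, an arc crossing each strand of $\Gamma_n$ once. A *site* is a subarc of an axis, or of a parallel copy, spanning three consecutive strands. A *window* is a subarc of an axis with ends on $\Gamma_n$, of one of two kinds:

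- an *edge window* contains all crossings of a strip axis;
- a *knot window* lies on a polygon axis and has at most $n_0$ crossings, so it goes less than once along $K$.

Let $b\subset W$ be a bypass along a site in $A_i$, with $n_i\ge1$. Removing it gives the *destabilization* $G_b$, with $n_i$ lowered by one. Conversely $G$ is a *stabilization* of $G_b$. A bypass $b$ along any site in a polygon destabilizes $K$ to a Legendrian knot $K_b$.

### States

Draw a chord diagram on each face, with ends alternating with the points of $\Gamma_n$. Rounding corners gives a multicurve $\gamma_B$ on the boundary of each cell $B$. If every $\gamma_B$ is connected, we call the collection a *state*. By (F1), a state determines a configuration that is tight on each cell.

We use three kinds of *moves* on states:

- a *face move* transfers a bypass along a good arc in a face to the cell on the other side;
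- a destabilization removes a bypass along a good site in some $A_i$;
- a bypass may be attached to $W$ along any attaching arc in $\Sigma$.

The last two are computed by bypass surgery together with isotopies of the dividing set across the boundaries of faces. Each step of such an isotopy joins two adjacent chord ends or inserts an outermost chord. These are the annihilation and creation operators of [Ma1]. Each step changes cells by adding or removing collars and bypasses. By (F1), a move therefore either gives a state of the expected configuration or disconnects some $\gamma_B$. In the latter case the move *fails*, and the expected configuration is overtwisted.

Moves are local. A face move alters at most three chords. A destabilization alters only chord ends within five half-turns of the height of its site. The availability and outcome of a move depend on the rest of the state only through the way the curves $\gamma_B$ connect up.

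The next lemma is Honda's state traversal theorem [Ho2]. It follows from (F1) and (F2), since the faces can be isotoped off any overtwisted disc.

**Lemma 4.1.** *A tight configuration has a state, and all its states are connected by face moves. From any state of an overtwisted configuration, some sequence of face moves ends in failure.*

Thus the tight configurations of each level form a finite computable set, and bypass attachments act computably on them. The same applies to the handlebody $V$.

### The graph of configurations

An *insertion* $\iota$, for a given $n_0$, is a contact layer $T^\circ\times[0,1]$, invariant near the punctures. Its dividing set is $\Gamma_n|_{T^\circ}$ on one end. On the other end it is the same, with at least one extra left-handed turn around each foot. An insertion is specified by a finite sequence of bypass attachments. Gluing it to $W$ gives a configuration $\iota G$ with the same $n_0$ and higher level.

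Call $\iota$ *neutral* if its union with the tight handlebody $V$ is tight. This is decidable. If $\iota$ is neutral, then $\xi_{\iota G}$ is isotopic to $\xi_G$. Otherwise $\xi_{\iota G}$ is overtwisted.

Let $\mathcal G$ be the graph whose vertices are the configurations and a symbol $\bot$ of level $-1$. Join:

- each configuration to its stabilizations;
- each overtwisted configuration to $\bot$;
- $\iota G$ to $G$ if $\iota$ is neutral, and to $\bot$ otherwise.

Edges away from $\bot$ preserve the isotopy class of $\xi_G$, and every neighbor $G$ of $\bot$ has $\xi_G$ overtwisted. By (F3), **$\xi_G$ is overtwisted if and only if $G$ is connected to $\bot$.** Let $\mathcal G_N$ be the subgraph spanned by $\bot$ and the configurations with $n_0\le N$.

## 5. Slack

Let $O$ be an arc on a sphere with connected dividing set $\gamma$. Suppose it meets $\gamma$ at $p_0,\dots,p_r$ in order, with $p_0,p_r$ its ends. Orient both arcs of $\gamma\setminus\{p_0,p_r\}$ from $p_0$ to $p_r$. An interior crossing is *forward* if its direction is that of a left-handed helix rising along $O$, and *backward* otherwise. The *slack* of $O$ is the number of backward crossings. In particular, a site is good exactly when it has slack $1$.

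**Lemma 5.1.**

(a) *If $O$ contains no good site, then $\gamma$ is a left-handed double helix along $O$, and the slack is zero.*

(b) *A bypass surgery disjoint from $O$ that keeps $\gamma$ connected changes the slack by at most $5$.*

*Proof.* (a) Suppose $\gamma$ and $O$ form a bigon at interior crossings $p_i,p_{i+1}$. The two sites containing both points have oppositely directed middle crossings, so one of them is good. If there is no such bigon, $O$ and $\gamma$ are in minimal position in the annulus $S^2\setminus\{p_0,p_r\}$, so $\gamma$ is a double helix. In a right-handed helix every site is good.

(b) The number of forward minus backward crossings is an algebraic intersection number in this annulus. Its change is the intersection of $O$ with a closed cycle, so it can be computed using any spanning arc. Use a push-off of one of the old arcs of $\gamma$. It misses the old curve and meets the new one at most nine times. ∎

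Fix $g\ge20$ larger than the number of crossings on any strip axis with $n_i\le1$. Call a window of a state *slack* if its slack is at least $g$. A slack edge window on $A_i$ forces $n_i\ge2$, and a slack knot window forces $n_0\ge2$.

**Lemma 5.2.** *Let $b,b'$ be bypasses along sites in $A_i$, where $i\ge1$ and $n_i\ge2$. Suppose they are disjoint, or lie in one cell of a state along one window. Then $G_b$ and $G_{b'}$ are equal, have a common destabilization, or are both overtwisted.*

*For sites in polygons, the same holds for the exteriors of $K_b$ and $K_{b'}$.*

*Proof.* Suppose first that $b,b'$ are disjoint. Orient the helices upward. Surgery along a site joins its lower two strands on the forward side, and its upper two on the backward side. Comparing the order of their points along the two helices shows that two disjoint sites are in one of three positions.

1. They can be isotoped into disjoint ranges of heights. Then removing both bypasses gives a common destabilization.
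2. They are parallel across the same three strands. Then each is trivial after surgery on the other, so the results are equal.
3. Their midpoints are on different helices, each between the ends of the other site. Then the lower half of one site, the upper half of the other, and two arcs of the helices bound a rectangle, a pinwheel in the sense of [Ma1]. The two surgeries close it into a contractible dividing curve, so both exteriors are overtwisted.

Now suppose $b,b'$ lie in a cell $B$ along a window $O$. Extend $O$ to a Legendrian ruling arc of $A_i$, or to a ruling longitude of $\partial V_0$. This is Legendrian isotopic to the edge, or to $K$. Shrink $B$ away from the rest of its boundary and enlarge it slightly along $O$. We obtain a tight ball that meets the ruling in one unknotted arc and contains both destabilizations. By (F3), they agree if their signs agree, and have a common destabilization otherwise. ∎

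## 6. Large states

At each foot $v$, measure heights along the adjacent annulus starting from $v$. A *corner* of a face is a boundary side together with its two adjacent edge sides. A *band* is a family of consecutive parallel chords joining the same two distinct sides.

A *stack* of thickness $t$ and offset at most $d$ is a choice of a height $a_v$ at each foot, with two properties.

- At each corner, with feet $v,v'$, there is a band parallel to the boundary side whose ends cover $[a_v,a_v+t]$ and $[a_{v'},a_{v'}+t]$. Its chords join heights $a_v+s$ and $a_{v'}+s'$ with $|s-s'|\le d$.
- Above each polygon, these bands and the strands joining them form a left-handed double helix in $\gamma_B$.

Suppose $t$ is large compared with $d$ and an even integer $k$. To *shorten* the stack by $k$, delete $k$ chords from the middle of each band and $k$ half-turns at each foot. This only removes whole turns from helices. So it gives a state of lower level, and it commutes with moves away from the stack, including their failure. Shortening a substack gives the same result.

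**Proposition 6.1.**

(a) *There is a computable $N_0$ such that every state with $n_0>N_0$ has a slack window.*

(b) *Given $N$, one can compute $d$ with the following property. For every $t$, each state with $n_0\le N$ and level above a computable threshold has a slack edge window, or a stack of thickness $t$ and offset at most $d$.*

*Proof.* For (a), take a state with large $n_0$ and no slack window. For (b), take one with $n_0\le N$ and no slack edge window. Here "bounded" means computably bounded in terms of the model, and also of $N$ in case (b).

**Step 1: almost every crossing lies in a helix.** Call a crossing $p_i$ on an axis $O$ *regular* if the arcs of $\gamma_B$ leaving it forward and backward next meet $O$ at $p_{i+2}$ and $p_{i-2}$, as in a left-handed double helix. We claim that all but boundedly many crossings are regular. In case (b), polygon axes have boundedly many crossings and can be ignored.

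Isotope $\gamma_B$ to remove interior bigons with $O$ one at a time. Each removal deletes two crossings that are adjacent among those surviving. There is a bounded $w$ such that, while at most $gw$ pairs have been deleted, $O$ can be cut at surviving crossings into at most $w$ windows. For a strip take $w=1$. For a polygon, use that $n_0$ is large and the number of crossings is at most a constant times $n_0$.

A deleted pair lies in one window. Its two points are oppositely directed crossings on an arc of $\gamma_B$ avoiding the ends of that window. So it contributes one to the slack of the window. Hence fewer than $gw$ pairs can be deleted.

The survivors then form a double helix. If it is right-handed, all survivors interior to windows are backward, and $O$ has boundedly many crossings. If it is left-handed, the deletions affect boundedly many turns. This proves the claim.

**Step 2: normal discs.** Apart from boundedly many chords near feet, a chord returning to its own side produces an irregular crossing. So there are boundedly many such chords, and boundedly many maximal bands.

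For regular $p_i$, let $\delta_i$ be the turn of $\gamma_B$ from $p_i$ to $p_{i+2}$. Its *itinerary* is the sequence of maximal bands, strips and polygons it traverses. Consecutive turns $\delta_i,\delta_{i+1}$ cobound rectangles with disjoint interiors. All but boundedly many of these consist entirely of regions between consecutive chords of a band and regions between parallel strands. For those, the two turns have the same itinerary.

We can therefore delete boundedly many points from $\gamma_B$ so that, at each remaining crossing $p_i$, the turns $\delta_{i-2},\dots,\delta_{i+2}$ have the same itinerary. Each sufficiently long remaining arc contains a shortest return to an axis, and this return crosses every axis at most once. The itinerary of the whole arc is periodic with that period.

Closing one period along the axis gives the boundary of a normal disc. Curves with different cyclic itineraries are disjoint, since a turn crossing the closing segment has the same itinerary. For each of the boundedly many cyclic itineraries $c$, let $w_c$ count its complete periods.

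**Step 3: a normal surface.** Consider the following homogeneous equations in nonnegative variables $w_c$ and $\ell$.

- The total weights passing through a maximal band from its two adjacent cells agree.
- The total weight crossing a boundary side is $\ell$ times its intersection number with a horizontal circle in $A_0$.

Our weights, with $\ell=2n_0$, satisfy these equations up to bounded error. The system has bounded size and coefficients. By Hoffman's error bound [Hof], it has an exact nonnegative rational solution within bounded distance. An integer multiple of that solution is a normal surface $F$, whose boundary consists of some number $\ell'$ of horizontal circles.

**Step 4: $\chi(F)+\ell'=0$.** Cap $F$ with meridian discs of $V_0$. The resulting closed surface consists of $P$ discs in $V$ and $Q$ discs in cells, and has $E$ arcs in faces. Its Euler characteristic is $P-E+Q$.

Number the points of $\Gamma_n$ consecutively on each side, put chord ends at half-integers, and extend this coordinate to a real line. Following chords across a band, or strands across a strip or polygon, gives isometries between these lines. Transport around each disc is a translation, which we count positively in the left-handed direction. These translations sum to zero, because each arc contributes with opposite signs to its two adjacent discs.

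Around a disc in $V$ the translation is $2$. Around a disc in a cell it is $2$ once corner rounding is included, by regularity. Each rounded corner contributes $+\frac12$. To check this sign, take a square times $\mathbb R$ in $\ker(\cos z\,dx-\sin z\,dy)$. Its sides have horizontal dividing curves, and rounding its four corners produces the left-handed double helix.

A disc with $j$ arcs in faces has $2j$ corners, so its translation without rounding is $2-j$. Summing gives $2P+2Q-2E=0$.

**Step 5: conclusion.** By (M2), the exact solution is a multiple of the cusp torus and has $\ell=0$. Thus $n_0$ is bounded, which proves (a).

In case (b), the weights are within bounded distance of $p$ times the cusp torus, where $p$ grows with the level. Each corner has $p+O(1)$ chords parallel to its boundary side, and there are boundedly many other chords. So the corner chords join heights differing by at most a bounded $d$. There are boundedly many ends of maximal bands and irregular crossings. For large $p$, some range of heights of any prescribed length avoids all of these at every foot. This range gives the stack. ∎

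## 7. Bounding the twisting of the knot

Fix a configuration $G$ and a set of *allowed* sites, and consider only windows whose sites are all allowed. A *valuation* assigns a value $\operatorname{val}(b)$ to each bypass in $W$ along an allowed site. The value must be unchanged by isotopy of the bypass and by sliding its attaching arc, and must satisfy:

- **(V0)** $\operatorname{val}(b)=\bot$ if removing $b$ leaves $W$ overtwisted.
- **(V1)** Disjoint bypasses have the same value if one lies along a slack window of a state.
- **(V2)** Bypasses in one cell of a state along one slack window have the same value.

A bypass is *visible* in a state if it lies in a cell.

**Lemma 7.1.**

(a) *If removing $b$ leaves $W$ tight, then after sliding, $b$ is visible in a state of $G$.*

(b) *Suppose a state has a slack window. Then all its visible bypasses have the same value. If a face move succeeds, some bypass is visible both before and after it. If a face move fails, the common value is $\bot$.*

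*Proof.* (a) Slide the attaching arc onto a side of a face. This is possible in at least one direction, because the feet are ten turns apart. Choose convex faces so that this face contains the bypass half-disc. The open cells miss the half-disc, so they are tight. A parallel copy of the half-disc lies in an adjacent cell.

(b) Let $O\subset\partial B$ be the slack window. Given a visible bypass, push $O$ off its attaching arc and remove the bypass. By Lemma 5.1, a bypass along $O$ remains. Now (V1) and (V2) give the first assertion. Applying the same argument to the bypass transferred by a face move gives the second.

Suppose a face move fails. First remove the transferred bypass from its cell. The failure occurs when it is attached from outside to a tight ball $B'$, along an arc $\beta$ that is good for $B'$. If $O$ is on another cell, a bypass along $O$ misses the resulting overtwisted ball, and (V0) applies.

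Suppose $O\subset\partial B'$. Even after removing a bypass along $\beta$ from inside $B'$, the slack of $O$ is at least $g-10$. So $B'$ contains disjoint bypasses along $\beta$ and along $O$. Remove only the latter. Then $\beta$ is still good, and the attachment from outside is still overtwisted. Again (V0) applies. ∎

By a *knot* we now mean a contact structure on $X$ with the dividing set given by some $n_0\ge0$, up to isotopy that may move the boundary. Let $\mathcal K$ be the graph that joins each knot to its stabilizations, and each knot with overtwisted exterior to $\bot$.

**Proposition 7.2.** *Let $N\ge N_0$. Two vertices of $\mathcal K$, each either $\bot$ or a knot with $n_0\le N$, that are connected in $\mathcal K$ are connected through such vertices. If $\xi_G$ is overtwisted and $G$ has $n_0\le N$, then $G$ is connected to $\bot$ in $\mathcal G_N$.*

*Proof.* Let $K$ have $n_0>N_0$. It suffices for the first statement to show that all lower neighbors of $K$ lie in one component of the part of $\mathcal K$ below $n_0$. We can then remove the highest vertices from any path.

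Fix a representative of $K$ relative to the boundary, and consider the configurations $G$ inducing it. Allow all polygon sites, and all strip sites on annuli with $n_i\ge1$. By induction on $|G|$, we define a component $c(G)$ and show that every allowed bypass has value $c(G)$, where
$$\operatorname{val}(b)=\begin{cases}\text{the component of }K_b&\text{for a polygon site},\\ c(G_b)&\text{for a strip site}.\end{cases}$$
We also show that $c(G)$ is the component of $\bot$ when $G$ is overtwisted.

Condition (V0) holds by definition and induction. Lemma 5.2 and induction give (V2). They also give (V1) when both bypasses are on the knot or on the same edge. Disjoint bypasses on different edges give a common destabilization. If $b$ is on the knot and a disjoint $b'$ is on an edge, then $b$ survives in $G_{b'}$, so its value is $c(G_{b'})$ by induction. Thus we have a valuation.

Every state of $G$ has a slack window, by Proposition 6.1(a). Lemmas 4.1 and 7.1 now show that the valuation is constant, and equals $\bot$ if $G$ is overtwisted. This completes the induction.

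The function $c$ is unchanged by stabilizing edges, so it is constant by (F3). Every destabilization of $K$ comes from a bypass along a site in $A_0$, and the edges can be chosen to miss it. If $X$ is overtwisted, the edges can be chosen to miss an overtwisted disc. So all lower neighbors of $K$ lie in the component $c$.

The same observations lift a path in $\mathcal K$, step by step, to a path in $\mathcal G$ with the same values of $n_0$. This gives the second statement. ∎

## 8. Shortening a stack at bounded cost

A stack determines a *tail*: keep the part of the state below the top of the stack, and continue the stack periodically forever. This is a diagram on $T\times[0,\infty)$ whose half-infinite cells have connected dividing sets.

Moves make sense for tails. By locality, any finite sequence of moves on a tail can be performed on every state having that tail and a thick enough stack. Indeed, the part of $\gamma_B$ beyond a full turn of a helix is a single arc, just as it is in the tail after adding a point at infinity.

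**Lemma 8.1.** *For each tail one can find a finite sequence of face moves and steps along edges of $\mathcal G$, keeping $n_0$ fixed, that does one of the following: it reaches $\bot$, or it returns to the same tail with all large heights lowered by the same even integer $k>0$.*

*Proof.* It suffices to prove existence, since we can then search.

Realize the tail by a contact structure on $T\times[0,\infty)$, including the edge neighborhoods, that is periodic at large heights. To do so, choose periodic characteristic foliations on the faces and annuli. Cut each cell by a periodic sequence of discs whose boundaries meet the helix twice, and fill the resulting balls using (F1).

Choose a convex boundary-parallel torus in the periodic region, meeting the edge neighborhoods in standard discs. Let $T_1,T_2,\dots$ be disjoint translates of it, and let $Z_i$ be the region below $T_i$. There are three cases.

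*Some $Z_i$ is overtwisted.* After stabilization, the edges miss an overtwisted disc. By (F2), some sequence of face moves then fails.

*All $Z_i$ are tight, and one has Giroux torsion.* The torsion layer contains a convex torus with the same dividing set as $\partial V_0$, lying above a torus of meridional slope. Stabilize the edges so that they cross this convex torus in standard position, with enough turns below it. The region below it is then an insertion. It is not neutral, because the meridional torus gives an overtwisted disc after $V_0$ is glued in. By (F2) and (F3), we reach a neighbor of $\bot$.

*All $Z_i$ are tight without Giroux torsion.* By (F4), some $Z_j$ is isotopic to some $Z_i$, with $i<j$, modified by a Dehn twist. Here the upper boundaries are identified by translation. Support the twist in an invariant collar of $\partial V_0$, and realize the edges in the twisted collar by sufficiently stabilized Legendrian arcs. This defines a neutral insertion $\iota$.

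By (F3), the edges in $Z_j$ and those in $\iota Z_i$ have a common stabilization. By (F2), their face systems are then connected by face moves supported in a compact set. Removing $\iota$ leaves the original tail, with large heights lowered by the distance from $T_i$ to $T_j$. ∎

The next lemma makes the cost independent of the part of the state below the stack.

**Lemma 8.2.** *Given $N$ and $d$, one can compute $k_0,H,C$ and a finite set $\mathcal I$ of insertions with the following property. Let $x$ be a state with $n_0\le N$ and a stack of offset at most $d$ and thickness at least $H$. Let $x'$ be obtained by shortening it by $k_0$. Then $x$ and $x'$ are joined in $\mathcal G_N$ by a path of level at most $|x|+C$, using only insertions from $\mathcal I$.*

*Proof.* We perform identical moves on $x$ and $x'$ below the stack. If these reach $\bot$, they do so from both states, and we are done.

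Whenever a strip has a good site more than $d+10$ half-turns below the stack, destabilize along it. Suppose there is no such site, and consider the chords below the stack at a corner. Boundedly many have an end on the boundary side, near a foot, or near the stack, with bounds depending on $N$ and $d$. None of the others returns to its own side, since an innermost such chord would give a good site. So the others form a single band between the two edge sides.

It follows that there is a computable $D$ such that the base heights $a_v$ differ by at most $D$. Moreover, by Lemma 5.1(a), the heights from $D$ to $\min a_v-D$ form a second stack, of offset at most $D$.

The tail of this lower stack belongs to a finite computable set. Apply Lemma 8.1 to every member of that set. If the lower stack is thick enough for the corresponding sequence of moves, perform it. This lowers the level, after a temporary increase that is uniformly bounded. Then start again.

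The process stops with all $a_v$ computably bounded. Now the tail of the original stack also belongs to a finite computable set. Apply Lemma 8.1 to this set, and let $k_0$ be a common even multiple of the resulting integers $k$. Repeating the appropriate sequence $k_0/k$ times joins the two states, unless it joins both to $\bot$.

Only finitely many sequences have been used. They determine $H$, $C$ and $\mathcal I$. ∎

## 9. Bounding the level

Fix $N$. Take $d$ from Proposition 6.1(b), and then $k_0,H,C,\mathcal I$ from Lemma 8.2. In this section all stacks have offset at most $d$, and $\mathcal G_N$ uses only insertions from $\mathcal I$. This does not affect Proposition 7.2, whose paths use no insertions.

For $t\ge H$, let $\mathcal G_N[t]$ be $\mathcal G_N$ with an extra edge for each shortening by $k_0$ of a stack of thickness at least $t$.

A face move, destabilization or insertion affects boundedly many short ranges of heights. After enlarging $H$ if necessary, there is therefore a computable $q$ with the following property:

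> $(*)$ Given a stack of thickness $qt$, and either one such operation or another stack of thickness $t$, there is a substack of thickness $t$ away from it. Shortening this substack commutes with the operation, or with shortening the other stack.

**Lemma 9.1.** *For $t\ge H$, one can compute $L(t)$ such that the following holds whenever $|G|>L(t)$. All lower neighbors of $G$ in $\mathcal G_N[qt]$ are connected in $\mathcal G_N[t]$ through vertices of level less than $|G|$.*

*Proof.* Choose $L(t)$ so that every state of $G$ has a slack edge window or a stack of thickness $q^2t$. Require the same for every $G'$ with $G=\iota G'$ and $\iota\in\mathcal I$.

Take values in the set of components of $\mathcal G_N[t]$ below level $|G|$. Allow the sites in each $A_i$ with $n_i\ge1$, including $i=0$, and consider only edge windows. Let $\operatorname{val}(b)$ be the component of $G_b$. This is a valuation, by Lemma 5.2 and because disjoint bypasses on different annuli commute. Call a stack *thick* if its thickness is at least $qt$, and let its value be the component of the shortened state.

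In any state of $G$, all visible bypasses and thick stacks have the same value. If there is a thick stack, this follows from $(*)$. Otherwise it follows from Lemma 7.1(b).

A successful face move preserves this value, and a failing one shows that it is $\bot$. If there is a slack edge window, this is Lemma 7.1(b). Otherwise there is a stack of thickness $q^2t$, and by $(*)$ a thick substack commutes with the move.

By Lemmas 4.1 and 7.1(a), all destabilizations of $G$ and all shortenings of thick stacks therefore lie in one component $c$. If $G$ is overtwisted, then $c$ contains $\bot$.

It remains to treat $G=\iota G'$. If $G'$ is overtwisted, then so is $G$, and both $G'$ and $\bot$ lie in $c$. Otherwise choose a state of $G'$. It has an edge destabilization or a shortening of a thick stack, with result $G'_1$, that commutes with $\iota$. Then $\iota G'_1$ lies in $c$. (In the stack case, if applying $\iota$ to the state fails, then $G$ and $\iota G'_1$ are both overtwisted, and the conclusion still holds.)

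If $\iota$ is neutral, the path $\iota G'_1,\ G'_1,\ G'$ shows that $G'$ lies in $c$. If not, $\iota G'_1$ is adjacent to $\bot$, so $\bot$ lies in $c$. ∎

**Proposition 9.2.** *Given $L$, one can compute $L'$ such that two vertices of level at most $L$ that are connected in $\mathcal G_N$ are connected through vertices of level at most $L'$.*

*Proof.* Put
$$L'=C+\max\{L,\ L(H),\ L(qH),\ \dots,\ L(q^CH)\}.$$
Take a path with maximal level $\lambda>L'$. Every edge joins distinct levels, so Lemma 9.1 removes all highest vertices of a path. Apply it $C+1$ times, with $t=q^CH,\dots,qH,H$. We obtain a path in $\mathcal G_N[H]$ of level at most $\lambda-C-1$.

Replace each shortening edge using Lemma 8.2. The result is a path in $\mathcal G_N$ of level at most $\lambda-1$. Induction finishes the proof. ∎

Merge all overtwisted configurations with $\bot$. The part of $\mathcal G_N$ of level at most $L'$ then becomes a finite computable graph, by Lemma 4.1. Taking $N=\max\{N_0,n_0\}$ in Propositions 7.2 and 9.2 gives:

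**Corollary 9.3.** *Given a model and a state of a configuration $G$, one can decide whether $\xi_G$ is tight.*

## 10. Proofs of the theorems

**Proof of Theorem A.** A state can be converted into an open book. In each face, successively cut off outermost chords by Legendrian arcs, and add neighborhoods of these arcs to $V$. The new exterior is cut into tight balls by discs meeting the dividing set twice. This is an explicit contact Heegaard splitting, and hence an open book [Gi3].

Given a connected contact manifold $M$, run two searches in parallel, using (F6). The first looks for a proof that $M$ is overtwisted. The second looks for a model, a state presenting a contact manifold $M'$, and Legendrian surgeries
$$M\#Y_j\longrightarrow M'\longrightarrow M\#Y'.$$

If $M$ is overtwisted, the first search succeeds. If $M$ is tight, the second succeeds, by Proposition 3.2 and Lemma 4.1. Whenever the second succeeds, Corollary 9.3 decides whether $M'$ is tight. By Proposition 3.2, this is also the answer for $M$. ∎

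**Proof of Theorem B.** By Lemma 3.1, a search finds a model for $X(\mu)$. Given a tight structure, choose a configuration for it that minimizes first $n_0$ and then the level. Its states have no slack window, so $n_0\le N_0$. They have no stack to which Lemma 8.2 applies, since shortening would give a smaller configuration for the same structure. By Proposition 6.1(b), the level is computably bounded. Corollary 9.3 now gives a finite list of tight structures containing every isotopy class.

To remove repetitions, suppose two listed configurations $G,G'$ give isotopic structures. By (F3) and Proposition 7.2, their knots are connected through knots with $n_0\le N_0$. Lift this path starting from $G$. It ends at a configuration whose structure on $X$ differs from that of $G'$ by a boundary Dehn twist.

Stabilize both knots once, with the same sign. The added basic slice contains a layer of linearly foliated tori. A Dehn twist supported there preserves the characteristic foliation of every torus, so it does not change the isotopy class [Gi2]. By (F3), $G$ and $G'$ are therefore connected in $\mathcal G_{N_0+1}$ without using insertions.

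Conversely, a path between listed configurations avoids $\bot$ and so gives an isotopy. Proposition 9.2 decides whether such a path exists. ∎
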